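\documentclass[12pt]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\Nm}{{\mathrm N}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Hecke eigenvalues in subexponential time]{Hecke eigenvalues for $GL_n$ in subexponential time}
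\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an inner form of $GL_n$ over a totally real or CM field, and fix a level. Assuming the generalized Riemann hypothesis, we show that the Hecke eigenvalues at a prime $\p$, on the rational cohomology in all degrees, can be computed in expected time $O(\Nm\p^{\varepsilon})$ for every $\varepsilon>0$. The algorithm is classical and uses no oracle. Its main ingredient solves norm equations in $\ell$-adic towers of number fields in polynomial time, with an exponent independent of $\ell$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $K$ be a totally real or CM field, and let $G$ be the multiplicative group of a central simple $K$-algebra of degree $n$. A neat compact open subgroup $U$ of its finite adelic points determines a manifold $Y_U$, which is a finite union of locally symmetric spaces $\Gamma\backslash X$. For almost all primes $\p$ of $K$, the Hecke algebra at $\p$ acts on $H^*(Y_U;\Z)$ through the standard operators $T_{\p,1},\dots,T_{\p,n}$.

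The modular symbol algorithm of Ash and Rudolph \cite{AR} computes Hecke operators in the top degree. Gunnells and McConnell \cite{GM} reached all degrees for groups attached to self-adjoint homogeneous cones, and McConnell and MacPherson \cite{MM} did so for $GL_n$ over any division algebra. There are also methods from algebraic geometry. For large $\p$, each approach meets an obstacle:
\begin{itemize}
\item The topological algorithms work with the Hecke correspondence itself, which has at least $\Nm\p^{k(n-k)}$ sheets for $T_{\p,k}$. Their cost is exponential in $\log\Nm\p$.
\item The geometric algorithms take time polynomial in $\log p$ for elliptic curves \cite{Sch} and classical modular forms \cite{CE}, and time $p^{1/2+o(1)}$ for a fixed arithmetic scheme \cite{Har}. But they need a variety that carries the eigenvalues. None is known for a general Bianchi class, or for a general class on a congruence subgroup of $SL_3(\Z)$.
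\end{itemize}

\subsection{}
We prove a subexponential bound that needs no variety. By GRH we mean the Riemann hypothesis for the $L$-functions of unitary Hecke characters of number fields.

\begin{theorem}\label{main}
Assume GRH. Fix $G$, $U$ and $\varepsilon>0$. There is a randomized algorithm that, given $\p$, computes the eigenvalues of $T_{\p,1},\dots,T_{\p,n}$ for every system of Hecke eigenvalues in $H^*(Y_U;\C)$. Its output is exact and always correct, and its expected running time is $O(\Nm\p^{\varepsilon})$.
\end{theorem}

The generalized eigenspaces do not depend on $\p$. So we also get the matrix of the semisimple part of $T_{\p,k}$ on each $H^i(Y_U;\Q)$, and the matrix of $T_{\p,k}$ itself on cuspidal cohomology.

The improvement on \cite{GM} is in running time. We do not treat torsion classes, or the Lorentz and exceptional cones, and we do not reach time polynomial in $\log\Nm\p$. The algorithm contains a finite table depending on $G$, $U$ and $\varepsilon$. We do not estimate the size of this table or the implied constant, and we make no claim of practicality.

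\subsection{}
To explain the method, take a Bianchi eigenclass with eigenvalues $a_\p\in\Z$. It has $\ell$-adic Galois representations \cite{HLTT}. As in Schoof's algorithm, we recover $a_\p$ from congruences. However, we use a \emph{fixed} number $r$ of primes $\ell$, and work modulo powers $\ell^k$ of size about $\Nm\p^{1/r}$. The field cut out modulo $\ell^k$ has degree $D=O(\ell^{4k})$, and is reached from a fixed field by central extensions. If it can be built in time $C_\ell D^{c}$, the total cost is $O(\Nm\p^{4c/r})$. Two things are therefore essential. The exponent $c$ must not grow quickly with $\ell$. And we cannot afford to factor integers or to compute class groups, since the numbers involved have about $D$ digits.

Building a central extension comes down to splitting symbol algebras $(a,b)$ of degree $\ell$ over fields of the tower. Galois descent and the Merkurjev--Suslin theorem turn such a problem into sums of symbols over a subfield $F$. These sums are long, and iterating would put their length into the exponent. The remedy is Lemma~\ref{shorten}: any sum can be cut down to $q$ terms, modulo symbols whose first entry lies in a subfield of index $q$ in $F$. If $F$ is cyclic over that subfield, such a symbol costs only $q^{O(1)}$ problems over the subfield (Lemma~\ref{easy}). A long sum is thus paid for by a long step down the tower. Factoring is avoided by carrying local certificates along, and by choosing auxiliary elements to be prime.

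The first algorithm (Theorem~\ref{alg1}) splits symbols. The second (Theorem~\ref{alg2}) uses it to climb the tower.

\subsection{}
Several ideas are borrowed. Lemma~\ref{shorten} adapts Matzri's argument with Kummer spaces \cite{Mat}. Lemma~\ref{merge} is an effective form of the classical common slot argument for global fields. The lattice reduction in Lemma~\ref{size}(2) is that of Ivanyos, R\'onyai and Schicho \cite{IRS}, who split algebras over a fixed field with a factoring oracle. Replacing factorization by random primes goes back to Pollard and Schnorr \cite{PS}, and sampling theorems close to Lemma~\ref{approx} are in \cite{BPW}. The reduction of cocycles to norm equations is treated in \cite{Preu}. Lemma~\ref{FS} is the Faltings--Serre argument. For a different reduction of computations to subfields, see \cite{BFHP}.

\section{Background}

This section relates Hecke eigenvalues to Galois representations and collects the algorithms for number fields that we need.

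\begin{definition}
Let $K$ and $H$ be number fields. A function $t$ from almost all primes of $K$ to $\OO_H$ is \emph{compatible} if there are integers $m,w$ and a finite set $S_0$ of rational primes with the following properties.
\begin{enumerate}
\item All conjugates of $t(\p)$ have absolute value at most $\Nm\p^w$.
\item For every $\ell$ and every embedding $\iota\colon H\to\Q_\ell$, there is a continuous $\rho\colon\Gal(\bar K/K)\to GL_m(\Z_\ell)$, semisimple over $\Q_\ell$, such that at each $\p$ outside $S_0\cup\{\ell\}$ it is unramified and $\tr\rho(\Frob_\p)=\iota t(\p)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{galois}
Let $(a_{\p,k})$ be a system of Hecke eigenvalues in $H^*(Y_U;\C)$. Fix $k$ and put $c=\binom nk!$. Then $t(\p)=c\,\Nm\p^{k(k-1)/2}a_{\p,k}$ is compatible.
\end{proposition}

\begin{proof}
Since $H^*(Y_U;\Z)$ is finitely generated, the eigenvalues are integers of a number field $H$, and all conjugate systems occur. By Franke \cite{Fra}, the system belongs to an automorphic representation with the infinitesimal character of the trivial representation. Take its cuspidal support, apply the Jacquet--Langlands transfer \cite{BR}, and take the cuspidal support again. We obtain cuspidal representations $\pi_j$ of $GL_{n_j}$, with $\sum n_j=n$, which together have the same infinitesimal character and almost all the same Satake parameters. Property (1) follows from the usual bounds for these parameters.

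Each $\pi_j|\det|^{(n_j-n)/2}$ is regular algebraic. By \cite[Theorem~A]{HLTT} it has a semisimple representation over $\bar\Q_\ell$, which outside $\ell$ and a fixed finite set is unramified and corresponds to $\pi_j|\det|^{(1-n)/2}$. The $k$th exterior power of the sum of these representations, dualized if the convention requires it, has Frobenius traces $\Nm\p^{k(k-1)/2}\iota a_{\p,k}$. Its character has values in $\Q_\ell$ by Chebotarev's theorem. The Schur indices divide $c$, so $c$ copies of it are defined over $\Q_\ell$. Choose a stable lattice.
\end{proof}

\subsection{}\label{conv}
Fix an odd prime $\ell$. A quantity is \emph{bounded} if it is bounded in terms of $\ell$ and, from \S\ref{tower} on, the fixed representation $\rho$. \emph{Polynomial} in $x$ means at most $Cx^c$, where $C$ is bounded and \emph{$c$ is an absolute constant}. Algorithms are randomized and always correct. Polynomial time means polynomial expected time and polynomial output size. We may compose an absolute number of such steps. In a loop whose length depends on $\ell$, we must reduce the size of the data at each pass.

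Fields and algebras are given by structure constants. The ring of integers is not assumed known unless we say so. The following take polynomial time.
\begin{enumerate}
\item[(A1)] Linear algebra over $\Z$, LLL reduction, ideal arithmetic, and factoring polynomials. For a given $p$: finding a $p$-maximal order and the places $v\mid p$, and computing in $F_v^\times/F_v^{\times\ell}$ \cite{Coh,Len}. Given the ramified primes: finding $\OO_F$ \cite{BL}. Given $\OO_F$: finding pseudo-bases \cite{BFH}.
\item[(A2)] For a central simple algebra and a given $p$: finding an order maximal at $p$, and so deciding where above $p$ the algebra splits \cite{IR}.
\item[(A3)] Given ideals of an order: finding a larger order and pairwise coprime invertible ideals over which they all factor (Ge; see \cite{BE}). We call these ideals a \emph{factor base}.
\item[(A4)] Given an invertible ideal $\fa=\sum Ra_i$ and an integer $m$: finding an element that generates $\fa$ at all primes dividing $m$.
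\end{enumerate}
For (A4), let $e_i\in R/m$ be the idempotent generating the high powers of $a_i\fa^{-1}$, and lift $\sum_i a_ie_i\prod_{j<i}(1-e_j)$. In particular we can find two elements such that, above each rational prime, one of them generates $\fa$.

\subsection{}
Let $F$ be a totally imaginary number field and $P$ a finite set of rational primes. Given \emph{test elements} $x_1,\dots,x_r\in F^\times$, sort the finite places $v$ not above $P$ by the vector of signs of the $v(x_i)$. A class whose vector is nonzero is a \emph{cell}. A factor base determines the cells, although it does not reveal the places in them. The next lemma is our only use of GRH.

\begin{lemma}\label{approx}
Let $Q$ be a bounded integer. Suppose that a target $\beta\in F^\times$ is given for each cell and for each place above $P$. Under GRH, we can find in polynomial time $y\in F^\times$ and an \emph{extra place} $v_0$ such that:
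\begin{enumerate}
\item $v(y/\beta-1)>0$ on each cell, and $y/\beta\in F_v^{\times Q}$ at each $v$ above $P$;
\item $y$ is a unit at every other finite place except $v_0$;
\item the rational prime below $v_0$ is unramified in $F$ and is not in $P$, and the test elements are units above it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=[F:\Q]$, and let $R_0$ be an order. Choose $m\ge3$ divisible by $\disc R_0$, by the primes in $P$, by the norms of numerators and denominators of the test elements and targets, and by all primes up to $z=(\log|\disc R_0|)^4$. By (A3) and the Chinese remainder theorem we find an order $R\supset R_0$, an element $x\in R$ and exponents $b,e$ as follows: for every $x'\in x+m^eR$, the element $y=m^{-b}x'$ satisfies (1) and is a unit at the other places above $m$. It suffices to find $x'$ for which the part of $\Nm x'$ prime to $m$ is a prime number.

Let $\Omega\subset F\otimes\R=\C^{g/2}$ be the product of the discs of radius $1/2$ about $1$. Let $\log T$ be a large fixed power of $e\log m$. We claim that a proportion $\gg1/(g\log T)$ of the $x'$ in $T\Omega$ succeed. Rounding random real points samples these $x'$ almost uniformly, so the claim proves the lemma.

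Let $\fa$ be the part of $x\OO_F$ above $m$, and write $m^{e+1}\OO_F=\fa\fm$. We may assume $m\mid\fm$. It is enough to treat a single coset of $\fa\fm$ in $x+m^eR$. Take a smooth $0\le\phi\le1$ supported in $\Omega$, with integral at least half the volume of $\Omega$. We choose it as a product of functions on the discs, whose derivatives of order at most $4$ are $g^{O(1)}$.

Let $\mathcal C$ be the id\`ele class group modulo the finite unit id\`eles congruent to $1$ modulo $\fm$. It is locally isomorphic to $(F\otimes\R)^\times$. The set $\Omega$ embeds in $\mathcal C$, because a ratio $u$ of two of its points has $|u-1|\le2<m$ in each coordinate. Put $X=T^g/\Nm\fa$ and $\phi_\sigma=\phi\cdot\Nm^\sigma$. Fourier inversion on $\mathcal C$ gives, for $\sigma=2$,
\[
\sum_{x'}\phi(x'/T)\,\Lambda(x'\fa^{-1})
=-X^\sigma\int_{\widehat{\mathcal C}}\widehat{\phi_\sigma}(\chi)\,\omega(\chi)\,\frac{L'}{L}(\sigma,\chi)\,d\chi .
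\]
Here $\Lambda$ is the von Mangoldt function, $|\omega|=1$, and the Euler factors above $m$ are omitted. Move to $\sigma=3/4$. The pole contributes
\[
\kappa^{-1}\,T^g\int\phi\Big/\operatorname{covol}(\fa\fm),
\]
where $\kappa$ is the residue of $L(s,1)$ at $1$. Indeed, the same integral with $L$ in place of $-L'/L$ counts all the lattice points.

On the new line, GRH gives $L'/L\ll\log(|\disc F|\,\Nm\fm)+g\log(2+|\xi|)$, where $\xi=(\xi_i)\in(\R\times\Z)^{g/2}$ is the infinite component of $\chi$. Integration by parts gives $|\widehat{\phi_\sigma}|\le g^{O(g)}\prod(1+|\xi_i|)^{-4}$. The $\chi$ with $\xi$ in a given unit box have measure $g^{O(g)}$, by Plancherel's formula for a character restricted to a box of side $1/(10g)$. So the error is at most $X^{3/4}g^{O(g)}\log(|\disc F|\,\Nm\fm)$. For our $T$ this is negligible, as is the contribution of prime powers and of primes of degree above one, provided $\kappa=O(1)$.

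To see that $\kappa=O(1)$, recall that under GRH the number of primes of norm at most $u$ is $\operatorname{Li}(u)+O(\sqrt u\,(\log|\disc F|+g\log u))$ \cite{LO}. Hence $\sum_{z<\Nm\p\le u}1/\Nm\p\le\log\log u+O(1)$. Every prime not dividing $m$ has norm above $z$, so Mertens' formula for $F$ gives $\kappa=O(1)$. The claim follows.
\end{proof}

\section{Witnessed Brauer Classes}

In this section we set up a calculus of explicit identities in Brauer groups. Its basis is that an existence theorem valid over all fields is given by finitely many formulas.

\begin{lemma}\label{compact}
Let $k$ be a number field. Consider fields $F\supset k$, equipped with a tuple $x$ and possibly further relations, and subject to a set of universal axioms. Let $\Psi_1,\Psi_2,\dots$ be quantifier-free formulas. Suppose that in each such $F$ some $\Psi_j(x,y)$ has a solution $y$. Then there is a finite list of pairs $(j,r)$, with $r$ a tuple of quotients of polynomials over $k$, such that in each $F$ one of the statements ``$r(x)$ is defined and $\Psi_j(x,r(x))$'' holds.
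\end{lemma}

\begin{proof}
This is a form of Herbrand's theorem. If no finite list works, the compactness theorem gives a model in which all these statements fail. Its subfield $k(x)$ is again a model, and contains no solution.
\end{proof}

\subsection{}\label{witness}
We write Brauer groups additively. For a power $q$ of $\ell$, let $(a,b)_q$ be the symbol algebra, formed with compatible roots of unity, and put $(a,b)=(a,b)_\ell$. A \emph{word} of length $r$ is a sum of at most $r$ symbols $(a,b)$. A \emph{witness} for $A=B$ is an isomorphism of $A\otimes B^{\mathrm{op}}$ with a matrix algebra.

Suppose that witnessed identities among boundedly many algebras of bounded degree imply, over every field, that further elements, algebras or identities exist. By Lemma~\ref{compact} we can compute these, with witnesses, in a bounded number of field operations. We then say that they are obtained \emph{formally}. Statements about a field $F(d^{1/q})$ are included, by taking coordinates and adding irreducibility to the axioms. So are statements about a valuation of either field, since the relation $v(a)\ge v(b)$ has universal axioms.

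We use the following facts, for fields of characteristic different from $\ell$ that contain $\mu_q$; see \cite{GS}.
\begin{enumerate}
\item[(B1)] The symbol induces an isomorphism $K_2(F)/q\to\Br(F)[q]$ \cite{MS}.
\item[(B2)] If $E/F$ is cyclic, every Galois-invariant class in $\Br(E)$ comes from $F$. If $E=F(d^{1/q})$, the classes split by $E$ are the $(d,g)_q$, and $(d,g)_q=0$ exactly when $g$ is a norm from $E$.
\item[(B3)] The corestriction of a symbol $(a,b)$ through an extension of degree $r$ is a word of length $r$ \cite{RT}.
\end{enumerate}
By (B1) and Lemma~\ref{compact} there is a number $\nu(q)$ such that, over any field containing $\Q(\mu_\ell)$, a class killed by $\ell$ and of index dividing $q^2\ell^{2^q}$ is a word of length $\nu(q)$. Choose powers of $\ell$
\[
q_0\ge\max(\ell,\nu(\ell)),\qquad q_1=\ell^s\ge\max(q_0,\nu(q_0)),\qquad Q=\ell q_1 .
\]
All fields over which we consider algebras will contain $\mu_Q$.

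\begin{lemma}\label{shorten}
Let $[E:F]=q$. A word of length $q+1$ over $E$ equals a word of length $q$ plus at most $q+1$ symbols with first entry in $F$.
\end{lemma}

\begin{proof}
Let the word be $\sum_{i=0}^q(a_i,b_i)$. Choose $t_i\in F$, not all zero, with $\sum t_ia_ib_{i+1}\cdots b_q=0$. Put $c_{-1}=0$ and $c_i=t_ia_i+b_ic_{i-1}$, so that $c_q=0$. When $t_i\ne0$, replace $a_i$ by $t_ia_i$. This changes the word by $(t_i,b_i)$.

Let $h$ be the first index with $t_h\ne0$, so that the $h$th symbol has first entry $c_h$. Suppose that the $(i-1)$st symbol has been brought to the form $(c_{i-1},e)$. Then
\[
(c_{i-1},e)+(a_i,b_i)=(c_{i-1},ea_i)+(a_i,b_ic_{i-1}).
\]
If $t_i=0$, the last symbol is $(c_i,a_i^{-1})$. If $t_i\ne0$ and $c_i\neq0$, it can be given first entry $c_i$, because $(x,y)=(x+y,-y/x)$. We continue until $c_i=0$, when it is $(a_i,-a_i)=0$.
\end{proof}

\subsection{}
Let $v$ be a valuation of $F$ with $v(\ell)=0$. To use Lemma~\ref{compact} we must allow $v$ to have any rank. Let $F^h$ be the henselization and $\kappa_v$ the residue field. Then $\Br(\kappa_v)$ is the Brauer group of the valuation ring of $F^h$, and it embeds in $\Br(F^h)$ \cite{JW}. A class is \emph{unramified} at $v$ if its image in $\Br(F^h)$ lies in this subgroup. A sum of symbols, of degrees dividing $Q$, is \emph{plain} at $v$ if in each symbol both entries are units or one entry lies in $U^1=\{u: v(u-1)>0\}$.

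\begin{lemma}\label{valued}
\begin{enumerate}
\item A class killed by $Q$ is unramified at $v$ if and only if it equals a sum that is plain at $v$.
\item If $(a,b)$ is unramified, it is isomorphic to some $(a',b')$ in which both entries are units or $a'\in U^1$.
\item Let $E=F(d^{1/q})$ with $q\mid Q$, and let $w$ extend $v$. If $B\in\Br(F)$ becomes unramified at $w$, then $B-(d,g)_q$ is unramified at $v$ for some $g\in F^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Elements of $U^1$ are $Q$th powers in $F^h$, so plain sums are unramified. Conversely, by (B1) for $\kappa_v$ we may subtract symbols of units and assume that the class dies over $F^h$. The group $F^\times/U^1$ is the same for $F$ and $F^h$. So is the quotient of $K_2$ by the symbols with an entry in $U^1$. Indeed, modulo $U^1$ a relation $\{x,1-x\}$ over $F^h$ becomes $\{x,1\}$, $\{1,1-x\}$, $\{x,-x\}$, or $\{x_0,1-x_0\}$ for some $x_0\in F$ with the same residue as $x$. Now apply (B1) to $F$ and $F^h$.

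(2) An unramified division algebra over $F^h$ has the same value group as $F$. If $v(a)$ and $v(b)$ were independent modulo $\ell$, we would have a division algebra with a larger value group. So after a monomial change of generators and a rescaling, $a$ is a unit. If $\ell$ divides $v(b)$, rescale $b$. Otherwise the residue of $a$ is an $\ell$th power, for the same reason as before, and we rescale $a$.

(3) The extension $E^h/F^h$ is cyclic, and its group maps onto $\Gal(\kappa_w/\kappa_v)$. The class in $\Br(\kappa_w)$ that represents $B$ is invariant, so it comes from some $B_0\in\Br(\kappa_v)$ by (B2). Then $E^h$ splits $B-B_0$, so $B-B_0=(d,g)_q$ over $F^h$. Multiplying $g$ by an element of $U^1$, we may take $g\in F$.
\end{proof}

\begin{definition}
A \emph{certificate} for an algebra $A$ over a number field consists of a finite set $P\ni\ell$ of rational primes and a bounded list of sums of symbols, of bounded length. Each sum is witnessed equal to $A$, and at every finite place not above $P$ one of them is plain.

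A \emph{problem} is a split algebra $A$ of bounded degree together with a certificate. To \emph{solve} it is to find a witness for $A=0$. It has \emph{length $r$} if $A$ is a word of length $r$, and is \emph{basic} if $r=1$.
\end{definition}

Certificates pass to sums, negatives, conjugates and restrictions, and across witnessed equalities. A certified class is locally trivial away from $P$. Our number fields have no real places, so by reciprocity a class that is locally trivial at all finite places but one is zero.

\begin{lemma}\label{size}
The following can be done in polynomial time.
\begin{enumerate}
\item Given a witness for $A=0$, find one whose size is polynomial in the size of $A$ and its centre.
\item Given an LLL-reduced basis of $\OO_F$ and a basic problem over $F$, either solve it, or find an isomorphic algebra with a certificate, both of size polynomial in $\log|\disc F|$. The number and length of the sums in the new certificate are bounded in terms of $\ell$ alone.
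\end{enumerate}
\end{lemma}

\begin{proof}
(1) Scale the given $\Q$-basis $(e_i)$ of $A$ so that its span $\Lambda$ is closed under multiplication, and declare it orthonormal. Let $W\ge 1$ bound the operator norms of the $e_i$ acting on the left. The witness gives a minimal left ideal $V$, of dimension $r$ over $\Q$. Take an LLL-reduced basis $(b_j)$ of $\Lambda\cap V$. The $e_ib_1$ span $V$, so all the $|b_j|$ agree up to a factor $2^{O(r)}W$. Hence the $e_i$ act in this basis by integer matrices with entries at most $2^{O(r^2)}W^2$. This small simple module gives a small witness.

(2) We first compute a maximal order. Lemmas~\ref{compact} and~\ref{valued}(2) give a bounded list of presentations $(a',b')$, with generators $\mathbf i,\mathbf j$, one of which is as in Lemma~\ref{valued}(2) at each place outside $P$. Take a factor base for $a$, $b$, the primes in $P$, and all nonzero $a'$, $b'$, $a'-1$. For each of its ideals $\fn$ prime to $P$, one presentation works at all places dividing $\fn$. If $a'$ and $b'$ are units, the $\mathbf i^r\mathbf j^{r'}$ span a maximal order there. If $a'\in U^1$, Hensel's lemma gives an $\ell$th root $\alpha$ of $a'$ in the $\fn$-adic completion. With $e=\ell^{-1}\sum_{r<\ell}(\mathbf i/\alpha)^r$, the $\mathbf j^re\mathbf j^{-r'}$ are matrix units. Their span needs $\alpha$ only to a precision proportional to the exponent of $\fn$ in $b'$. Above $P$ we use (A2), and at the remaining places the original generators. The lattice $\Lambda$ with these completions is a maximal order.

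At each complex embedding, send the original generators to scalar multiples of the standard diagonal and shift matrices, and sum the squared Frobenius norms. This defines a submultiplicative Euclidean norm, for which $\Lambda$ has covolume $|\disc F|^{\ell^2/2}$. Apply LLL to a rational approximation of it. If a basis vector has length below $1$, its reduced norm is an algebraic integer with all conjugates below $1$, and so vanishes. A zero divisor splits an algebra of prime degree, and we are done. Otherwise all basis vectors have length between $1$ and $2^{O(r^2)}$ times the covolume, where $r$ is the rank of $\Lambda$. The structure constants and the action of $\OO_F$ then have polynomial size.

In this new presentation, a pseudo-basis and (A4) give two $F$-bases, one of which spans $\Lambda$ at each place. Over any valued field with $v(\ell)=0$, a basis with integral structure constants and unit discriminant spans an Azumaya algebra. Lemmas~\ref{compact} and~\ref{valued}(1) therefore give a certificate with $P=\{\ell\}$.
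\end{proof}

\section{First Algorithm}

We now solve basic problems over the fields of an $\ell$-adic tower. GRH is assumed in this section and the next.

\subsection{}\label{tower}
Let $K$ be any number field. Let $\rho\colon\Gal(\bar K/K)\to GL_m(\Z_\ell)$ be continuous, with the cyclotomic character as a direct summand. Suppose that $\rho$ and $K/\Q$ are unramified outside a finite set $S\ni\ell$. Fix a large integer $i_0\ge2s$. Let $L_k$ be the field cut out by $\rho$ modulo $\ell^{i_0+k}$, and put $G_k=\rho(\Gal(\bar K/L_k))$. Then $\mu_Q\subset L_0$.

The image of $\rho$ is an $\ell$-adic Lie group, of some dimension $\delta\le m^2$. For large $i_0$, the logarithm maps $G_k$ onto $\ell^{i_0+k}\mathfrak g$ for a fixed lattice $\mathfrak g$ \cite{DDMS}. Thus $G_k$ is the set of $\ell^k$th powers in $G_0$, and $G_k/G_{k+i_0}\cong(\Z/\ell^{i_0})^\delta$ is central in $G_0/G_{k+i_0}$.

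Let $\FF$ be the set of fields $E$ with $L_j\subset E\subset L_{j+s}$ for some $j$. If $j\ge s$, then \emph{$E$ is cyclic of degree $q_1$ over a subfield, and all intermediate fields lie in $\FF$}. To see this, choose a basis of $G_{j-s}/G_{j+s}$ in which the subgroup fixing $E$ is $\bigoplus\ell^{k_i}\Z/\ell^{2s}\Z$, with $s\le k_i\le2s$. If we lower the largest $k_i$ by at most $s$, the exponents still lie in an interval of length $s$.

Put $D=[L_k:\Q]$. Since ramification is confined to $S$, the number $\log|\disc L_k|$ is at most a bounded multiple of $D\log D$. So, in an LLL-reduced integral basis, $L_k$ and each of its subfields have size polynomial in $D$.

\begin{theorem}\label{alg1}
Given $L_k$, the following algorithm solves a basic problem over a field $E\in\FF$ contained in $L_k$, in polynomial time.
\begin{enumerate}
\item Apply Lemma~\ref{size}(2). If $E\subset L_{3s}$, finish by exhaustive search.
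\item Choose $F\in\FF$ with $E/F$ cyclic of degree $q_0$. By Lemma~\ref{descent}, reduce to at most $q_0^2$ problems of length $q_1$ over $F$. Treat each of them as follows.
\item Choose a chain of subfields $F_q\in\FF$ with $F/F_q$ cyclic of degree $q$, for $q=q_0,\ell q_0,\dots,q_1$. By Lemma~\ref{shorten}, write the word as $\omega+\sum_q\eta_q$, where $\omega$ has length $q_0$, and $\eta_q$ has length $q^3$ and first entries in $F_q$.
\item By Lemma~\ref{merge}(1) for $F/F_{q_1}$, replace $\sum\eta_q$ by a word of length $2$. Reduce the basic problems that come from $\eta_q$ to basic problems over $F_q$ by Lemma~\ref{easy}, and solve these recursively.
\item A problem of length $q_0+2$ remains. Reduce it to basic problems over $F$ by Lemma~\ref{merge}(2), and solve these recursively.
\end{enumerate}
\end{theorem}

We prove the three lemmas first. Each reduction in them takes polynomial time, apart from the problems it hands on. Every solution received is first made small by Lemma~\ref{size}(1).

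\begin{lemma}\label{descent}
Let $E=F(d^{1/q})$ be an extension of number fields of degree $q$ dividing $q_1$, with group generated by $\sigma$. A problem $A$ of degree $\ell$ over $E$ reduces to $q$ problems $B'$ over $F$, each with a witness that $B'_E=(\sigma-1)^jA$ for some $j$. These reduce in turn to at most $q^2$ problems of length $\nu(q)$ over $F$.
\end{lemma}

\begin{proof}
The class $A_j=(\sigma-1)^jA$ is represented by a certified algebra of degree $\ell^{2^j}$. Since $(\sigma-1)^q\in\ell\Z[\sigma]$, we have $A_q=0$ formally. Suppose we have a witness for $A_{j+1}=0$. Then $A_j$ is invariant. By (B2) we formally obtain an algebra $B$ over $F$, of degree $q\ell^{2^j}$, with $B_E=A_j$. Also $\ell qB=\ell\cor A_j=0$.

Apply Lemma~\ref{compact} to parts (3) and (1) of Lemma~\ref{valued}. The hypothesis is that one of the sums in the certificate of $A_j$ is plain at $w$. We obtain boundedly many $g_i\in F^\times$ and sums $\Sigma_i$ witnessed equal to $B-(d,g_i)_q$, one of which is plain at each place outside $P$.

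As test elements take $d$, the $g_i$, and all nonzero $x$ and $x-1$ for the entries $x$ of the $\Sigma_i$. On each cell some $\Sigma_i$ is plain throughout, and we take $g_i$ as the target. At a place $v$ above $P$, take a target $g_v$ with $B=(d,g_v)_q$ over $F_v$. It exists because $B_E=0$. The local norm residue group is a cyclic $\ell$-group of order at most $q$, so we find $g_v$ by applying (A2) to the first $q$ powers of each generator of $F_v^\times/F_v^{\times\ell}$.

Let $g$ be given by Lemma~\ref{approx}, and put $B'=B-(d,g)_q$. The sums $\Sigma_i-(d,g/g_i)_q$ certify $B'$, once the prime below the extra place is added to $P$. The class $B'$ is locally trivial away from the extra place, and so is zero. A witness for this formally gives one for $A_j=0$. We reduce its size and pass to $j-1$.

Finally, $B'$ has degree dividing $q^2\ell^{2^q}$ and is killed by $\ell q$. Given a witness for $\ell^{i+1}B'=0$, the class $\ell^iB'$ is formally a word of length $\nu(q)$. It is zero and certified. We solve these $1+\log_\ell q\le q$ problems in turn, reducing the size of the witness for $\ell^iB'=0$ each time.
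\end{proof}

\begin{lemma}\label{merge}
Let $E$ be a number field. Let $F=E$, or let $E/F$ be cyclic with $E\in\FF$.
\begin{enumerate}
\item A word $\sum(a_i,b_i)$ over $E$ can be witnessed equal to a word of length $2$ by solving, for each $i$, at most $\ell+2$ basic problems over $E$ with first entries in $a_iF^\times$.
\item A problem of length $r$ over $E$ reduces to at most $\ell^2r$ basic problems over $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A common first entry.} Let $P=\{\ell\}$ if $F=E$, and $P=S$ otherwise. We find $f\in F^\times$ such that $w(x)\in\Z w(f)$ for every entry $x$ and every place $w$ of $E$ outside $P$. If $F=E$, apply (A4) to the product of a factor base. Otherwise take a coprime base in $\Z$ for the invariant factors of the groups $\OO_E/x'$, where $x'$ runs over numerators and denominators of the entries, and let $f$ be its product. This works because, for $w$ above an unramified $p$, the number $p^{w(x')}$ is $1$ or the $p$-part of an invariant factor.

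By Lemma~\ref{approx} in $F$ we may also arrange that $f\notin E_w^{\times\ell}$ for all $w$ above $P$. Suitable targets exist, since $F_v^\times/F_v^{\times\ell}$ has dimension at least $2$ and a cyclic extension kills at most a line.

Where $w(f)\neq0$, the ratio $w(x)/w(f)$ is constant on each ideal of a factor base. So (A4) gives elements $y_x$ such that, at each of these places outside $P$, some $x/(f^cy_x^\ell)$ with $0\le c<\ell$ is a unit. As test elements take all entries, $f$, the $y_x$, and these quotients.

\emph{First round.} Let $(a,b)$ be one of the symbols. For each cell and each place above $P$, we choose targets $\beta_0,\dots,\beta_{\ell-1}$ with product $b$, such that each $(af^{-j},\beta_j)$ is locally trivial.

On a cell, write $a=f^cy_a^\ell u$ and $b=f^{c'}y_b^\ell u'$ with units $u,u'$. (If $f$ is a unit on the cell, use $c=c'=0$ and $y_a=y_b=1$.) Start with all $\beta_j=1$. Multiply $\beta_c$ by $y_b^\ell u'$, then $\beta_0$ by $a^{c'}$, then $\beta_1$ by $(a/f)^{-c'}$. The product is $b$. Since $(x,x)=0$, the symbol $(af^{-j},\beta_j)$ equals $(u,u')$ if $j=c$, and equals $0$ otherwise.

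Above $P$, the subgroups $\langle af^{-j}\rangle$ of $E_w^\times/E_w^{\times\ell}$ have trivial intersection, as $f$ is not an $\ell$th power. Their orthogonal complements under the Hilbert symbol therefore generate the whole group. These complements are norm groups, and linear algebra finds the $\beta_j$.

Let $z_j$ be given by Lemma~\ref{approx} for the targets $\beta_j$. The identities
\[
(af^{-j},z_j)=(af^{-j},\beta_j)+(af^{-j},z_j/\beta_j)
\]
give a plain sum on each cell. So $(af^{-j},z_j)$ is certified, and it is zero by reciprocity. Solving these $\ell$ basic problems, we get a witness for
\[
(a,b)=\Bigl(f,\prod z_j^{\,j}\Bigr)+(a,b'),\qquad b'=b\Big/\prod z_j .
\]
Do this for all symbols, and let $\varpi$ be the product of the distinct rational primes below the extra places. The element $b'$ lies in $U^1$ on the cells, is an $\ell$th power above $P$, and is a unit at all other places prime to $\varpi$. Hence:
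\begin{itemize}
\item[$(*)$] $(a,b')$ is certified and locally trivial away from $\varpi$, and $a$ is a unit above $\varpi$.
\end{itemize}

\emph{Second round.} Let $(a,b')$ satisfy $(*)$. If it is nontrivial at $w\mid\varpi$, then $a$ is a unit that is not an $\ell$th power, and $\varpi$ is a uniformizer. So there is a target $e_w$ with $(a,e_w)=(\varpi,e_w)=(a,b')$ at $w$. Apply Lemma~\ref{approx} with test element $a$, the primes dividing $\ell\varpi$, and all other targets equal to $1$. For the resulting $e$, both $(a,e)$ and $(\varpi,e)$ are certified, and both equal $(a,b')$ by reciprocity. Solving $(a,b'/e)$ and $(a/\varpi,e)$ gives a witness for $(a,b')=(\varpi,e)$.

Adding up, we have written the word as $(f,e_1)+(\varpi,e_2)$, where the second term is certified and locally trivial away from $\varpi$. This proves (1). For (2), take $F=E$. The word is zero and certified, so $(f,e_1)$ satisfies $(*)$. The second round converts it to $(\varpi,e_3)$, and it remains to solve $(\varpi,e_2e_3)$. The total is $(\ell+2)r+3\le\ell^2r$.
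\end{proof}

\begin{lemma}\label{easy}
Let $E=F(d^{1/q})$ have degree $q$ dividing $q_1$, with $q\ge q_0$. A basic problem $(f,e)$ over $E$ with $f\in F$ reduces to at most $q^{11}$ basic problems over $F$.
\end{lemma}

\begin{proof}
If $f$ is an $\ell$th power in $E$, a root solves the problem. Otherwise put $M=F(f^{1/\ell})$, so that $[EM:M]=q$. Consider one of the $q$ problems $B'$ from Lemma~\ref{descent}. Since $\sigma$ fixes $f$, the class $B'_E$ is a symbol with first entry $f$, and $EM$ splits it. So, formally, $B'_M=(d,c)_q$ for some $c\in M$.

Its multiples $(d,c)_{\ell^i}$ are zero and certified. We split them for $i=1,2,\dots$ in turn, reducing the size of each witness. Let $\theta^{\ell^{i-1}}=d$. The previous witness gives $x\in M(\theta)$ of norm $c$. By the projection formula,
\[
(d,c)_{\ell^i}=\cor(d,x)_{\ell^i}=\cor(\theta,x).
\]
By (B3) this is formally a word of length $q$ over $M$. Lemma~\ref{merge}(2) reduces it to $\ell^2q$ basic problems over $M$. Lemma~\ref{descent} for $M/F$ reduces each of those to $\ell^2$ problems of length $\nu(\ell)$ over $F$. Lemma~\ref{merge}(2) reduces each of these to $\ell^2\nu(\ell)$ basic problems over $F$.

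At the end we have a witness for $B'_M=0$. Then $B'=(f,h)$ formally, and this is one more basic problem. Since $q\ge\max(\ell,\nu(\ell))$, the total is at most $q(q^2\ell^6\nu(\ell)+1)\le q^{11}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg1}]
The search in Step 1 concerns algebras of bounded size, and takes bounded time. Otherwise the subfields in Steps 2 and 3 exist by \S\ref{tower}. Step 2 uses $\nu(q_0)\le q_1$. In Step 3 we take $q$ in decreasing order. Passing from length $\ell q$ to length $q$ produces at most $(\ell-1)q(q+1)\le q^3$ symbols with first entry in $F_q$, and the whole step is formal. In Step 4, the problems that come from $\eta_q$ have first entries in $F_q$, because $F_{q_1}\subset F_q$. So Lemma~\ref{easy} applies. The word in Step 5 inherits a certificate from Step 2. Thus the algorithm is correct.

Step 4 makes at most $q_0^2\cdot q^3(\ell+2)\cdot q^{11}\le(q_0q)^{16}$ calls over $F_q$, which has index $q_0q$ in $E$. Step 5 makes at most $q_0^2\ell^2(q_0+2)\le q_0^{16}$ calls over $F$. So for each $i\ge1$ there are at most $\ell^{16i}$ calls over subfields of index $\ell^i$. Since
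\[
1+\sum_{i\ge1}\ell^{16i}(x/\ell^i)^{17}\le x^{17}\qquad(x\ge2),
\]
the recursion tree has at most $D^{17}$ nodes, by induction on the degree.

It remains to bound the sizes. After Step 1 the data at a node have size polynomial in $D$, whatever its input was. The only loops that feed their output back are the two in Lemma~\ref{descent} and the one in Lemma~\ref{easy}. Each passes on only a witness for an algebra fixed before the loop began, and Lemma~\ref{size}(1) keeps that witness small. In Lemma~\ref{merge} the symbols are treated independently within each round. The lemmas are nested to an absolute depth. So every object at the node, including the input of each recursive call, is reached by an absolute number of polynomial steps. Each node below the root therefore takes time polynomial in $D$, and the root takes time polynomial in the input.
\end{proof}

\section{Second Algorithm}

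In this section we construct $L_{k+1}$ from $L_k$, together with the trace of $\rho$ on its Galois group.

\subsection{}
Keep the notation of \S\ref{tower}, and suppose that $\rho$ is semisimple. The trace form on the $\Q_\ell$-span of its image is then nondegenerate. So there is $c\ge1$ such that, for all $j$ and all $\sigma$ in $\Gal(\bar K/K)$,
\begin{equation}\label{loss}
\tr\rho(\sigma\tau)\equiv\tr\rho(\tau)\ (\ell^{j+c})\ \text{ for all }\tau
\quad\Longrightarrow\quad\rho(\sigma)\equiv1\ (\ell^{j+1}).
\end{equation}
Take $i_0\ge c$ and put $N=\ell^c$, so that $\mu_N\subset L_0$. Enlarge $S$ until the ring of $S$-integers of $L_0$ is principal.

Closed subgroups of $1+\ell M_m(\Z_\ell)$ need at most $m^2$ generators \cite[Ch.~5]{DDMS}. Hence the image of $\rho$ needs at most $h=\lceil m^2(1+\log_2\ell)\rceil$. Let $\mathcal T$ be the finite set of primes given by Lemma~\ref{FS} below.

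\begin{theorem}\label{alg2}
Given $L_k$, and $\tr\rho(\Frob_{\mathfrak q})$ modulo $\ell^{i_0+k+c}$ for $\mathfrak q\in\mathcal T$, the following algorithm computes $L_{k+1}$, and $\tr\rho$ modulo $\ell^{i_0+k+1}$ as a function on $\Gal(L_{k+1}/K)$.
\begin{enumerate}
\item Construct the largest extension $\tilde L$ of $L_k$ that is unramified outside $S$ and Galois over $L_0$, with $\Gal(\tilde L/L_k)$ central in $\Gal(\tilde L/L_0)$ and killed by $N$.
\item Search the quotients of $\Gal(\tilde L/K)$ that have $h$ generators and map onto $\Gal(L_k/K)$, for a homomorphism $\rho'$ to $GL_m(\Z/\ell^{i_0+k+c})$ with the given traces on $\mathcal T$.
\item Let $L'$ be the fixed field of the $\sigma$ with $\tr\rho'(\sigma\tau)=\tr\rho'(\tau)$ for all $\tau$. Return the fixed field of the $\ell^{k+1}$th powers in $\Gal(L'/L_0)$, and the reduction of $\tr\rho'$.
\end{enumerate}
Its expected time is a bounded multiple of $\ell^{c_1k\log\ell}$, where $c_1$ depends only on $m$.
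\end{theorem}

\begin{lemma}\label{cocycle}
Let $\gamma$ be a $2$-cocycle of $\Gal(L_k/L_0)$ with values in $\mu_N$. In time polynomial in $D$ we can decide whether $\gamma=\partial\phi$ for a cochain $\phi$ with values in $L_k^\times$, and if so find $\phi$.
\end{lemma}

\begin{proof}
The crossed product is unramified outside $S$, so (A2) decides whether it is split. Suppose that it is. Refine $L_0\subset\dots\subset L_k$ to a chain of steps of degree $\ell$. All its fields lie in $\FF$. We go down the chain, and all ideals below are taken prime to $S$.

At a field $E$ we hold a coboundary $\gamma$ on $\Gamma=\Gal(E/L_0)$ with values in $E^\times$, and a cochain of ideals $\fa$ with $\partial\fa=(\gamma)$. Initially $\fa=1$. We may replace the pair by $(\gamma/\partial y,\fa/(y))$ for any cochain $y$. At the end, $\phi$ is the product of the $O(\log D)$ cochains $y$ that we have used.

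First we make the pair small. Put $\Div x=(-\log\|x\|_w)_w$, over all places $w$. Extend $\fa$ to a real cochain $\alpha$ with $\partial\alpha=\Div\gamma$, using $|\Gamma|^{-1}\sum_\tau\Div\gamma(\sigma,\tau)$ for the components of $\alpha_\sigma$ at $S$ and at infinity. The sum of all components of $\alpha_\sigma$ is a homomorphism $\Gamma\to\R$, and so vanishes. Round the components at $S$ to get an ideal, and apply LLL to it in the metric given by the infinite components. This yields $y_\sigma$ for which $\|\alpha_\sigma-\Div y_\sigma\|_1$ is polynomial in $D$. The new pair therefore has size polynomial in $D$.

Now let $E=F(d^{1/\ell})$ be the next step, with group generated by the central element $\tau$. Write the crossed product as $\bigoplus Eu_\sigma$, with $u_1=1$. Then $b=u_\tau^\ell$ lies in $F$, the symbol $(d,b)$ is zero, and $(b)=\Nm_{E/F}\fa_\tau$. Also $(d)$ is the $\ell$th power of the ideal $d^{1/\ell}\OO_E\cap F$. By (A4), choose pairs of local generators $y_1,y_2$ for that ideal and $x_1,x_2$ for $\fa_\tau$. The four symbols $(d/y_i^\ell,\,b/\Nm x_j)$ certify $(d,b)$. Theorem~\ref{alg1} now expresses $b$ as a norm, and we rescale $u_\tau$ so that $u_\tau^\ell=1$.

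For each representative $\sigma$ of $\Gamma/\langle\tau\rangle$, the commutator of $u_\sigma$ and $u_\tau$ is an element of $E$ of norm $1$. By Hilbert's Theorem 90 we rescale $u_\sigma$ so that it commutes with $u_\tau$. Put $u_{\sigma\tau^j}=u_\sigma u_\tau^j$. Then $\gamma$ is inflated from a cocycle of $\Gal(F/L_0)$ with values in $F^\times$, which is again a coboundary.

The restriction of $\fa$ to $\langle\tau\rangle$ is now a cocycle, so $\fb=\sum_j\fa_{\tau^j}$ satisfies $\fb=\fa_\tau\,\tau\fb$. Replace $\fa_\sigma$ by $\fa_\sigma\,\sigma\fb/\fb$, which makes $\fa_\tau=1$. The relations $\partial\fa(\sigma,\tau)=\partial\fa(\tau,\sigma)=1$ give $\fa_{\sigma\tau}=\fa_\sigma=\tau\fa_\sigma$. As $E/F$ is unramified outside $S$, the cochain $\fa$ also comes from $F$.
\end{proof}

\begin{lemma}\label{central}
The degree $[\tilde L:L_k]$ is bounded, and $\tilde L$ can be computed in time polynomial in $D$.
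\end{lemma}

\begin{proof}
Let $\Gamma=G_0/G_k$. The Kummer group of $\tilde L$ consists of the invariant classes $x\in L_k^\times/L_k^{\times N}$ whose valuations outside $S$ are divisible by $N$. Writing $\sigma x/x=\phi_\sigma^N$, we map $x$ to the class of $\partial\phi$ in $H^2(\Gamma,\mu_N)$. The kernel is generated by the $S$-units of $L_0$. The target has bounded order, because $G_0$ is finitely presented and $G_k$ has $\delta$ generators. This bounds the degree.

Compute $H^2(\Gamma,\mu_N)$ by linear algebra, and apply Lemma~\ref{cocycle} to each class. When it gives $\phi$, Hilbert's Theorem 90 gives $x$ with $\sigma x/x=\phi_\sigma^N$. Let $\fb=\sum_\sigma\phi_\sigma\OO_{L_k}$. Then $x\fb^N$ is invariant, so outside $S$ it is an ideal of $L_0$. In this fixed field, lattice reduction and a finite table give a generator. Dividing $x$ by it gives an element of the Kummer group with the prescribed class. Adjoin the $N$th roots of these elements and of the $S$-units of $L_0$.
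\end{proof}

\begin{lemma}\label{FS}
There is a finite set $\mathcal T$ of primes of $K$ outside $S$ with the following property. For any $j$, two continuous representations $\Gal(\bar K/K)\to GL_m(\Z/\ell^j)$ that are unramified outside $S$, and have the same Frobenius traces on $\mathcal T$, have the same trace.
\end{lemma}

\begin{proof}
By Hermite's theorem, only finitely many Galois extensions of $K$ have degree at most $\ell^{2m^2}$ and are unramified outside $S$. Choose $\mathcal T$ so that its Frobenius classes cover each of their groups. Let $R$ be the ring spanned by the image of the sum of the two representations. As a subgroup of $(\Z/\ell^j)^{2m^2}$, it satisfies $|R/\ell R|\le\ell^{2m^2}$. So the Frobenius classes at $\mathcal T$ cover the image of Galois in $R/\ell R$. By Nakayama's lemma they span $R$. The difference of the two traces is linear on $R$ and vanishes on them.
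\end{proof}

\begin{proof}[Proof of Theorem~\ref{alg2}]
Step 1 is Lemma~\ref{central}. By its definition $\tilde L$ is Galois over $K$, and it contains $L_{k+c}$ because $i_0\ge c$. So the search in Step 2 succeeds. By Lemma~\ref{FS}, any $\rho'$ that it finds satisfies $\tr\rho'\equiv\tr\rho$. Then $L_{k+1}\subset L'\subset L_{k+c}$ by \eqref{loss}, and Step 3 returns $L_{k+1}$. We present this field by a reduced integral basis.

There are boundedly many quotients in Step 2, each of order at most a bounded multiple of $\ell^{km^2}$. For each we try all $h$-tuples of elements and all $h$-tuples of matrices. Since $h=O(m^2\log\ell)$, this gives the stated bound. The other steps are polynomial in $D$.
\end{proof}

\subsection{}
We finish by combining several primes $\ell$. Together with Proposition~\ref{galois}, the following result proves Theorem~\ref{main}.

\begin{theorem}\label{final}
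Assume GRH. Let $t$ be a compatible function over any number field, and let $\varepsilon>0$. Then $t(\p)$ can be computed in expected time $O(\Nm\p^\varepsilon)$.
\end{theorem}

\begin{proof}
Let $\ell_1<\dots<\ell_r$ be the first $r$ odd primes that split completely in $H$. For large $r$ we have $\ell_r\le r^2$. For each $\ell=\ell_i$ and each embedding $H\to\Q_\ell$, take the associated representation and add the cyclotomic character. This adds $\Nm\p$ to the trace, and the dimension is still independent of $\ell$. The table of the algorithm holds the fixed data for these representations: $S$, $c$, $i_0$, $L_0$ and the formulas from Lemma~\ref{compact}. It also holds the exact values of $t$ on each $\mathcal T$ and above each $S$.

The coordinates of $t(\p)$ in an integral basis of $H$ are less than $C\,\Nm\p^w$ in absolute value, for a constant $C$. Let $k_i$ be least with $\ell_i^{k_i}\ge(2C\,\Nm\p^w)^{1/r}$. For each embedding, apply Theorem~\ref{alg2} repeatedly to reach $L_{k_i}$, and find a Frobenius element at $\p$ by (A1). This gives $t(\p)$ modulo $\ell_i^{k_i}\OO_H$. The Chinese remainder theorem then gives $t(\p)$.

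For fixed $r$, the expected time is
\[
O\Bigl(\sum_i\ell_i^{\,c_1k_i\log\ell_i}\Bigr)=O\bigl(\Nm\p^{\,2c_1w(\log r)/r}\bigr).
\]
Neither $c_1$ nor $w$ depends on $r$. So the exponent is below $\varepsilon$ once $r$ is large.
\end{proof}

\end{document}
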